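# The hyperdeterminant of a 3-tensor is NP-, #P- and VNP-hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hillar and Lim conjectured that it is NP-hard to decide whether the hyperdeterminant of a 3-tensor vanishes. We prove this by a deterministic reduction, already for symmetric n×n×n tensors. We also show that approximating the magnitude of the n×n×n hyperdeterminant is #P-hard, and that polynomial-size circuits for it would imply VP = VNP. The starting point is the theorem of Ancona and Ottaviani that the unstable hyperplanes of a Steiner bundle have normal crossings. We develop it into a nondegeneracy criterion valid in every format.

## 1. Introduction

A tensor $T$ of format $(k_1+1)\times\dots\times(k_d+1)$, with all $k_i\ge1$, is a multilinear form on $\prod_i\mathbb C^{k_i+1}$. Write $\partial_iT(x)$ for the linear form $T(x_1,\dots,x_{i-1},\,\cdot\,,x_{i+1},\dots,x_d)$. A *singular point* is a tuple of nonzero vectors, taken up to scaling, at which all $\partial_iT$ vanish. The tensor is *degenerate* if it has a singular point.

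Put $K=\sum k_i$. The format is *admissible* if $2k_i\le K$ for all $i$. It is a *boundary format* if equality holds for some $i$. In an admissible format the degenerate tensors form a hypersurface $\Delta$. Its primitive irreducible integer equation is the hyperdeterminant $\mathrm{Det}$ [GKZ].

### Previous work

Hillar and Lim [HL, §1 and Conjecture 13.1] conjectured the following for 3-tensors.

1. Deciding $\mathrm{Det}=0$ is NP-hard.
2. Approximating the distance to $\Delta$ is NP-hard.
3. Evaluating $|\mathrm{Det}|$ is #P-hard, for entries in $\{0,1\}$.
4. $\mathrm{Det}$ is VNP-hard.
5. These statements remain true in format $n\times n\times n$.

The best previous result I know is due to Narayanan [N]: vanishing is NP-hard for tensors of order **at least four**, under **randomized** reductions. Majumdar [M] discusses the removal of randomness as an open derandomization problem. Joux and Narayanan [JN] give circuit upper bounds in boundary format.

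More is known for the multivariate resultant. Its vanishing is NP-hard (see [GKP]), and it can be computed in the counting hierarchy [AGS]. Bürgisser [B, §1.4] reports a recent proof that polynomial-size circuits for the resultant of quadrics imply VP = VNP. I know that work only through his account.

### Results

Distances are taken in the spectral norm $\|T\|=\max|T(x)|$, the maximum over tuples of complex unit vectors.

**Theorem A (vanishing and distance).** The following problems are NP-hard under deterministic many-one reductions.

1. Given a symmetric integer $n\times n\times n$ tensor $T$, distinguish $\mathrm{Det}\,T=0$ from $\mathrm{dist}(T,\Delta)\ge1$.
2. The same problem, without symmetry, for any fixed order $d\ge3$ and any prescribed sequence of admissible formats. We require only that the $\nu$-th format can be written in unary in time $\nu^{O(1)}$ and that its third largest $k_i$ is at least $2\nu$.
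3. Given a 3-tensor of boundary format with entries in $\{0,1\}$, decide whether $\mathrm{Det}\,T=0$.

The integer $\mathrm{Det}\,T$ can have exponentially many digits. We therefore ask only for an approximation to its logarithm, which is a short output.

**Theorem B (magnitude).** The following problems are #P-hard, by reductions that make two queries, both to nondegenerate tensors.

1. Given an integer $n\times n\times n$ tensor, compute $\log_2|\mathrm{Det}\,T|$ with error at most $2^{n/2}$.
2. Given a 3-tensor of boundary format with entries in $\{0,1\}$, compute $\log_2|\mathrm{Det}\,T|$ with error at most $1$.

Let $\mathrm{size}(\cdot)$ denote arithmetic circuit size over $\mathbb C$.

**Theorem C (circuits).** Let $N=n^2$. For each of the formats $(2N+1)\times(2N+1)\times(2N+1)$ and $(2N+1)\times(N+1)\times(N+1)$,
$$\mathrm{size}(\mathrm{per}_n)\le n^{O(1)}\,\mathrm{size}(\mathrm{Det}).$$

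**Scope.** Statements 1–4 of the conjecture are thus proved, with VNP-hardness understood as in Theorem C. Statement 5 is proved with one exception: our cubic tensors have integer entries of polynomial bit length, and I do not obtain entries in $\{0,1\}$ in cubic format.

One should not expect a projection in Theorem C. Under GRH, degeneracy is in AM by Koiran's theorem [Ko], whereas vanishing of integer permanents is coNP-hard. A p-projection of the permanent from $\mathrm{Det}$, with rational constants of polynomial length, would then give coNP ⊆ NP/poly.

### Method

A nondegenerate 3-tensor of boundary format defines a Steiner bundle. The rank-one matrices in its space of slices correspond to the unstable hyperplanes of the bundle. Ancona and Ottaviani [AO, Theorem 3.10] prove that these hyperplanes must have normal crossings. Conversely, arrangements with normal crossings give the logarithmic bundles of Dolgachev and Kapranov [DK].

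So a single hyperdeterminant can test exponentially many minors for vanishing, a task that is NP-hard [Kh]. Section 2 extends this mechanism to all admissible formats, where no Steiner bundle is available. We also use deformations of the "identity" tensor of [AO], which is multiplication of polynomials.

We use three facts from [GKZ, Chapters 1 and 14].

* **(G1)** $\mathrm{Det}$ is a semi-invariant of $\prod GL_{k_i+1}$. A general $T\in\Delta$ has exactly one singular point, which depends rationally on $T$.
* **(G2)** A tensor of format $(k+l+1)\times(k+1)\times(l+1)$ is degenerate if and only if its $k+l+1$ bilinear slices have a common zero $(y,z)$ with $y,z\neq0$. In this format $\mathrm{Det}$ is homogeneous of degree $\binom{k+l}{k}$ in each of these slices.
* **(G3)** For $d=3$, the degrees of $\mathrm{Det}$ have generating function $(1-z_1z_2-z_1z_3-z_2z_3-2z_1z_2z_3)^{-2}$. Putting $z_i=1/3$ gives $\deg\mathrm{Det}\le3^{K+1}$.

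## 2. A normal crossing criterion in every format

Fix an admissible format and put $h=\lfloor K/2\rfloor$, so that $h\ge k_i$ for all $i$. Consider
$$T(x)=\sum_{r=0}^h c_r\prod_{i=1}^d\ell_{ir}(x_i),\tag{1}$$
where the $\ell_{ir}$ are linear forms. The $i$-th arrangement has *normal crossings* if any $k_i+1$ of the forms $\ell_{i0},\dots,\ell_{ih}$ are independent.

When all $d$ arrangements have normal crossings, let $\kappa\ge1$ bound the operator norms of all the resulting square matrices and of their inverses. Put
$$\theta=\frac1{2(h+1)\kappa^2},\qquad Q=\theta^{-3d}.$$

**Theorem 1.**

(a) If some arrangement fails to have normal crossings, then $\mathrm{Det}\,T=0$.

(b) Suppose that all arrangements have normal crossings, that $c_1\ne0$, and that $|c_r|\ge Q|c_{r-1}|$ for $1\le r\le h$.

* If $c_0\neq0$, then $\mathrm{dist}(T,\Delta)\ge|c_0|\theta^d$.
* If $c_0=0$, then $x$ is singular if and only if, for every $r\ge1$, at least two of the numbers $\ell_{ir}(x_i)$ vanish.

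*Proof.* Put $g_{ir}=c_r\prod_{j\ne i}\ell_{jr}(x_j)$, so that $\partial_iT(x)=\sum_rg_{ir}\ell_{ir}$.

(a) Suppose $\sum_{r\in J}\lambda_r\ell_{1r}=0$, with $|J|=k_1+1$ and $\lambda\neq0$. Choose $x_1\ne0$ on which these forms vanish. There are $s=h-k_1$ indices outside $J$. We claim that
$$\sum_{j\ge2}\min(k_j,s)\ge2s.$$
This is clear if two of these $k_j$ exceed $s$. If none does, the sum is $K-k_1\ge2s$. If exactly one does, the others sum to at least $K/2-k_1\ge s$.

Choose integers $0\le s_j\le\min(k_j,s)$ with $\sum_{j\ge2}s_j=2s$. List each $j$ consecutively $s_j$ times, and pair position $p$ with position $p+s$. This assigns two distinct indices $j\ge2$ to each $r\notin J$.

Impose $\ell_{jr}(x_j)=0$ for every assigned pair $(j,r)$. These conditions leave a product of projective spaces of dimension at least $K-k_1-2s\ge k_1$. The condition $(g_{1r})_{r\in J}\in\mathbb C\lambda$ consists of $k_1$ linear equations in its Segre embedding, so it has a solution.

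At that solution $g_{ir}=0$ for all $i$ when $r\notin J$, and $g_{ir}=0$ for $i\ge2$ when $r\in J$. Also $\sum_{r\in J}g_{1r}\ell_{1r}=0$. So $x$ is singular.

(b) Let the $x_i$ be unit vectors. Put $u_{ir}=|\ell_{ir}(x_i)|\le\kappa$ and $G=\max_{i,r}|g_{ir}|$. Since $\theta\sqrt{k_i+1}<1/\kappa$,
$$\text{for each } i,\text{ at most } k_i \text{ indices } r \text{ have } u_{ir}<\theta.\tag{2}$$
We claim that
$$\max_i\|\partial_iT(x)\|\ge G/(2\kappa).\tag{3}$$
Assume $G>0$. Choose $i$ for which the maximum $G$ is attained, and let $E=\{r:|g_{ir}|\ge\theta G\}$.

Suppose $|E|\ge k_i+2$. By (2) there are $r<s$ in $E$ with $u_{is}\ge\theta$. For $j\neq i$,
$$Gu_{js}\ge|g_{js}|u_{js}=|g_{is}|u_{is}\ge\theta^2G,$$
so $u_{js}\ge\theta^2$. Hence $G\ge|g_{is}|\ge|c_s|\theta^{2d-2}$. On the other hand,
$$\theta G\le|g_{ir}|\le|c_r|\kappa^{d-1}\le|c_r|\theta^{1-d}.$$
Thus $c_r\neq0$ and $|c_s|\le\theta^{2-3d}|c_r|<Q|c_r|$, a contradiction.

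So $E$ lies in a set $I$ of size $k_i+1$. The terms of $\partial_iT(x)$ indexed by $I$ sum to a form of norm at least $G/\kappa$. The other terms contribute at most $(h+1)\theta G\kappa=G/(2\kappa)$. This proves (3).

It follows that $x$ is singular if and only if $G=0$. This gives the assertion for $c_0=0$.

Now let $c_0\ne0$. By (2), at most $K<2(h+1)$ of the $u_{ir}$ are below $\theta$. So for some $r$ at most one of them is, and $G\ge|c_0|\theta^{d-1}$. If $T'$ is singular at $x$, then
$$\|T-T'\|\ge\max_i\|\partial_iT(x)\|\ge|c_0|\theta^d.\qquad∎$$

**Corollary.** In every admissible format, the least rank and the least border rank of a tensor with $\mathrm{Det}\neq0$ both equal $\lfloor K/2\rfloor+1$.

Indeed, a tensor of rank at most $h$ has the form (1) with $\ell_{10}=0$, and $\Delta$ is closed. Part (b) supplies nondegenerate tensors with $h+1$ terms.

## 3. Proof of Theorem A(1) and A(2)

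An instance of SUBSET SUM consists of positive integers $w_1,\dots,w_\nu,w$. Let $Z$ be the number of index sets whose $w_j$ sum to $w$. Deciding $Z>0$ is NP-complete, and computing $Z$ is #P-complete.

**Lemma 2.** Given $k\ge\nu$ and $h\ge k+\nu$, one can construct distinct positive integers $a_1,\dots,a_h$ and an integer $b$ such that exactly $Z$ subsets of the $a_r$ sum to $b$, all of them of size $k$. The construction takes time polynomial in $h$ and the input length, and the bit lengths are linear in these.

*Proof.* Let $\Omega=1+w+\sum w_j$. Take the numbers $\Omega4^j$ for $1\le j\le h-\nu$, and $\Omega4^j+w_j$ for $1\le j\le\nu$. Put $b=w+\Omega\sum_{j=1}^k4^j$.

Reduction modulo $\Omega$ forces the selected $w_j$ to sum to $w$. The base-4 digits then force exactly one number to be chosen for each $j\le k$, and none for $j>k$. ∎

From now on $V_k$ is the space of polynomials in $t$ of degree at most $k$. For $x\in V_k$, we write $x_j$ for the coefficient of $t^j$. Put
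$$\lambda_\tau(x)=x_{k-1}+\tau x_k.$$
On a monic polynomial of degree $k$, this equals $\tau$ minus the sum of the roots.

The evaluations at $k$ distinct points have a one-dimensional common kernel, spanned by the monic polynomial with those roots. So $\lambda_\tau$ and the evaluations at $a_1,\dots,a_h$ have normal crossings if and only if no $k$ of the $a_r$ sum to $\tau$. (Encodings of this kind go back to [Kh] and [E].) The leading coefficient and these evaluations always have normal crossings.

Order the format so that $k_1\ge k_2\ge\cdots$. Then $k_2\ge\nu$ and $h-k_2\ge\lfloor k_3/2\rfloor\ge\nu$. Apply Lemma 2 with $k=k_2$, and make the following choices in (1).

* For $r\ge1$, $\ell_{ir}$ is evaluation at $a_r$ on $V_{k_i}$.
* $\ell_{20}=\lambda_b$, and every other $\ell_{i0}$ is the leading coefficient.
* $c_r=Q^{r+1}$.

If $H$ bounds the integer coefficients of these forms, take $\kappa=((h+1)H)^{h+1}$. By Cramer's rule this is a valid bound whenever normal crossings hold. So $T$ is an integer tensor computable in polynomial time.

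By Theorem 1, $Z>0$ implies $\mathrm{Det}\,T=0$, and $Z=0$ implies $\mathrm{dist}(T,\Delta)\ge Q\theta^d\ge1$. This proves A(2).

In cubic format, use $\ell_{i0}=\lambda_b$ in all three factors. The tensor is then symmetric, which proves A(1). ∎

## 4. Two product formulas

A singular point is a *node* if the Hessian of $T$, in an affine chart of $\prod\mathbb P^{k_i}$, is nondegenerate there. The next lemma is classical; compare [D].

**Lemma 3.** Suppose the singular points of $T$ are nodes $p_1,\dots,p_\mu$. Then the lowest homogeneous part of $B\mapsto\mathrm{Det}(T+B)$ is $C\prod_jB(p_j)$, with $C\ne0$.

*Proof.* By compactness, for small $B$ every singular point of $T+B$ is near some $p_j$. By the implicit function theorem, $T+B$ has exactly one critical point near $p_j$ in the chart. Its critical value is a holomorphic function $v_j(B)=B(p_j)+O(\|B\|^2)$.

Near $T$, the hypersurface $\Delta$ is therefore the union of the smooth branches $v_j=0$. These have distinct tangent hyperplanes. Since $\mathrm{Det}$ is a reduced equation, it equals a unit times $\prod v_j$. ∎

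Let $P$ be monic of degree $h=k+l$. Sums and products indexed by $yz=P$ run over the $\binom hk$ ways of distributing the labelled roots of $P$ between monic polynomials $y,z$ of degrees $k,l$.

Let $\varphi_1,\dots,\varphi_h$ be a basis of the linear forms on $V_h$ that vanish at $P$. For a bilinear form $f$ on $V_k\times V_l$, define the boundary-format tensor
$$A_f(x,y,z)=x_0f(y,z)+\sum_{s=1}^hx_s\varphi_s(yz).$$
The following is an instance of the Poisson product formula.

**Lemma 4.** Let $f_0=y_kz_l$. Then $\mathrm{Det}\,A_{f_0}\ne0$, and
$$\mathrm{Det}\,A_f=\mathrm{Det}\,A_{f_0}\cdot\prod_{yz=P}f(y,z).$$

*Proof.* The last $h$ slices vanish exactly when $yz\in\mathbb CP$. So $\mathrm{Det}\,A_{f_0}\neq0$ by (G2).

Suppose $P$ has distinct roots. By (G2), $f\mapsto\mathrm{Det}\,A_f$ has degree $\binom hk$ and vanishes on the $\binom hk$ distinct hyperplanes $f(y,z)=0$. This gives the formula. The general case follows by continuity, since the basis $(\varphi_s)$ can be deformed with $P$. ∎

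## 5. Counting

### Proof of Theorem B(1)

Let $m\ge\nu$ be large, and put $k=2m$, $n=2m+1$, $h=3m$. Take $a_r,b$ from Lemma 2. Set
$$\Gamma=2^{h+5},\qquad\tau_1=\Gamma b+1,\qquad\tau_2=\Gamma b+2,\qquad W=3^{K+3}.$$
For $\tau\in\{\tau_1,\tau_2\}$ define
$$T_\tau(\varepsilon)=\varepsilon\,\lambda_\tau(x)\,y_kz_k+\sum_{r=1}^hWQ^r\,x(\Gamma a_r)\,y(\Gamma a_r)\,z(\Gamma a_r).$$
Normal crossings hold because $\Gamma\nmid\tau$. As in Section 3, choose one integer $Q$ of polynomial length that serves for both values of $\tau$.

The tensor $T_\tau(0)$ does not depend on $\tau$. By Theorem 1(b), at a singular point $x,y,z$ together have at least $6m$ zeros among the $\Gamma a_r$. Each has at most $2m$. So the singular points correspond to ordered partitions $(S_1,S_2,S_3)$ of $\{1,\dots,h\}$ into sets of size $m$. Here $x=\prod_{r\notin S_1}(t-\Gamma a_r)$, and $y,z$ are defined likewise from $S_2,S_3$.

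In the chart of monic polynomials, the $6m$ evaluations that vanish at such a point are local coordinates. The quadratic part of $T_\tau(0)$ pairs them off, with nonzero coefficients. So all singular points are nodes.

Let $e=\binom{2m}m$ and $\sigma_I=\Gamma\sum_{r\in I}a_r$. Lemma 3 gives
$$\mathrm{Det}\,T_\tau(\varepsilon)=C\varepsilon^\mu\prod_{|I|=2m}(\tau-\sigma_I)^e\;\prod_\rho(1-\varepsilon/\rho).$$
Here $C\ne0$ is independent of $\tau$, and $\rho$ runs over the nonzero roots in $\varepsilon$.

By Theorem 1(b), every $\rho$ has $|\rho|>W$. By (G3) there are at most $W/9$ of them. For $|u|\le1/2$ we have $\bigl|\log_2|1+u|\bigr|\le3|u|$. So at $\varepsilon=1$ the last product changes $\log_2|\mathrm{Det}|$ by at most $1/3$.

The ratio $(\tau_2-\sigma_I)/(\tau_1-\sigma_I)$ equals $2$ for each of the $Z$ solutions. For every other $I$ it is within $1/(\Gamma-1)$ of $1$, and there are at most $2^h$ such $I$. Hence
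$$\left|\,\log_2\frac{|\mathrm{Det}\,T_{\tau_2}(1)|}{|\mathrm{Det}\,T_{\tau_1}(1)|}-eZ\,\right|\le\frac e8+\frac23.$$
Since $e\ge4^m/(2m+1)$, two answers with error at most $2^{n/2}$ determine $Z$. ∎

### Proof of Theorems A(3) and B(2)

We use Lemma 4, with $P$ chosen so that the $\varphi_s$ can have coefficients in $\{0,1\}$.

Let $m$ be large and at least the length of the instance. Lemma 2 with $k=m$ gives $a_1,\dots,a_{2m}$ and $b$, each with $O(m)$ bits. Put $\Gamma=2^{m^2}$, $D=2m+1$ and
$$P_0=\prod_r(t-\Gamma a_r)=\sum_{i=0}^{D-1}p_it^{D-1-i}.$$
Choose $J=O(m^3)$ such that $2^J$ exceeds $\Gamma b+2^m$ and every $|p_i|$.

Define $\rho_{3j}=2^j$ and $\rho_{3j+1}=\rho_{3j+2}=-2^j$ for $0\le j<J$. For each integer $c$ with $|c|<2^J$, binary expansion gives a set $E(c)$ with $\sum_{j\in E(c)}\rho_j=c$. Let
$$R(u)=\sum_{j=0}^{3J-1}\rho_ju^{3J-1-j},\qquad P(t)=P_0(t)R(t^D).$$
Then $P$ is monic of degree $h=3JD-1=O(m^4)$. Since $|\rho_j|\le2^j$, all roots of $R(t^D)$ have modulus less than $4$.

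For $0\le j<3J$ and $0\le i<D$, let $v_{j,i}$ be the coefficient of $t^{h-jD-i}$, viewed as a linear form on $V_h$. Then $v_{j,i}(P)=\rho_jp_i$. The following $h$ forms vanish at $P$:

* $v_{j,i}+v_{3\lfloor j/3\rfloor,i}$, for $3\nmid j$ and all $i$;
* $v_{j,i}+v_{j-1,i}+v_{j-2,i}$, for $3\mid j$, $j>0$ and all $i$;
* $v_{0,i}+\sum_{j\in E(-p_i)}v_{j,0}$, for $i\ge1$.

Their vanishing determines every coordinate from $v_{0,0}$. So they form a basis $(\varphi_s)$ as in Lemma 4. Each $\varphi_s(yz)$ is the indicator matrix of a union of antidiagonals.

Take $k=m$, $l=h-m$ and
$$f_\tau(y,z)=y_{m-1}z_l+\sum_{j\in E(\tau)}v_{j,0}(yz).$$
The first monomial lies on the antidiagonal of $v_{0,1}$, which the sum does not use. So all entries of $A_{f_\tau}$ lie in $\{0,1\}$. By Lemma 4,
$$\mathrm{Det}\,A_{f_\tau}=C\prod_{yz=P}(\tau-\sigma(y)),$$
where $\sigma(y)$ is the sum of the roots of $y$, and $C\neq0$ is independent of $\tau$.

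If the roots of $y$ taken from $P_0$ sum to $\Gamma b$, then there are $m$ of them, and $y$ has no other roots. So exactly $Z$ factorizations have $\sigma(y)=\Gamma b$, and all others have $|\sigma(y)-\Gamma b|\ge\Gamma-4m$. Taking $\tau=\Gamma b$ proves A(3).

Now compare $\tau=\Gamma b+2^m$ with $\tau=\Gamma b+1$. Each solution contributes a factor $2^m$ to the ratio of the two hyperdeterminants. Each other factorization contributes $1+O(2^{m-m^2})$, and there are at most $h^m=2^{O(m\log m)}$ of them. The base-2 logarithm of the absolute ratio is therefore $mZ+o(1)$. This proves B(2). ∎

## 6. Proof of Theorem C

We use two standard circuit operations, each at a cost polynomial in $M$.

* From a circuit for $F$, of any degree, one obtains circuits for its homogeneous parts of degree at most $M$. If $F(0)=1$, the same holds for the power series $\log F$.
* If a Laurent polynomial in an auxiliary variable has exponents in $[-M,M]$, then each of its coefficients and values is a fixed linear combination of its values at any $2M+1$ distinct nonzero points.

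For $P$ monic of degree $2N$ and $f$ bilinear on $V_N\times V_N$, put
$$S_m(P,f)=\sum_{yz=P}f(y,z)^m.$$

### 6.1 From power sums to the permanent

**Lemma 5.** Let $N=n^2$. Then $\mathrm{per}_n(X)$ is a linear combination of $n^{O(1)}$ expressions $S_m(P,f)$. In each of them $m\le n^{O(1)}$, $P$ is independent of $X$, and $f$ is affine in $X$.

*Proof.* Number the cells of $X$ by $1,\dots,N$. Write $i\sim j$ if cells $i<j$ share a row or a column. For $e\in\{0,1\}^N$ put
$$q(e)=\sum_ie_i+(n+1)\sum_{i\sim j}e_ie_j.$$
For $s\le n$, we have $q(e)=s$ exactly when $e$ is a partial permutation matrix with $s$ ones. Such a matrix extends to $(n-s)!$ permutations.

Choose a polynomial $\psi$ of degree $n^{O(1)}$ with $\psi(s)=(-1)^{n-s}(n-s)!/n!$ for $0\le s\le n$, and with $\psi=0$ at all larger values of $q$. Apply the identity
$$n!\prod_{i=1}^n u_i=\sum_{I\subseteq[n]}(-1)^{n-|I|}\Bigl(\sum_{i\in I}u_i\Bigr)^n$$
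to each term of the permanent. This gives
$$\mathrm{per}_n(X)=\sum_{e\in\{0,1\}^N}\psi(q(e))\Bigl(\sum_iX_ie_i\Bigr)^n.\tag{4}$$

Take $P=\prod_{i=1}^N(t-i)(t-i-\delta)$ and put $D_i=\prod_{j\neq i}(i-j)$. Define bilinear forms
$$\chi=-\sum_i\frac{y(i)z(i+\delta)+y(i+\delta)z(i)}{\delta^2D_i^2},\qquad E_{ij}=-\frac{y(i)z(j+\delta)}{\delta^2D_iD_j}.$$

In a factorization $yz=P$, call $i$ *split* if exactly one of $i,i+\delta$ is assigned to $y$. The $i$-th numerator in $\chi$ is $-\delta^2D_i^2+O(\delta^3)$ if $i$ is split, and zero otherwise. So $\chi$ equals the number of split indices plus $O(\delta)$.

On every factorization, $E_{ij}=O(\delta^{-2})$. Suppose all indices are split. Let $e_i=1$ if $i+\delta$ is assigned to $y$, and $e_i=0$ otherwise. Then
$$y(i)=-\delta e_i(D_i+O(\delta)),\qquad z(j+\delta)=\delta e_j(D_j+O(\delta)),$$
so $E_{ij}=e_ie_j+O(\delta)$.

Put $\hat q=\sum_iE_{ii}+(n+1)\sum_{i\sim j}E_{ij}$ and $\hat\ell=\sum_iX_iE_{ii}$. Let $\phi(s)=\binom sN$ and $w=2(n+\deg\psi)+1$. Consider
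$$\sum_{yz=P}\phi(\chi)^w\,\psi(\hat q)\,\hat\ell^{\,n}.$$
Factorizations with an unsplit index contribute $O(\delta)$. By (4), the sum equals $\mathrm{per}_n(X)+O(\delta)$. It is a Laurent polynomial in $\delta$ with polynomially bounded exponents, so interpolation recovers its constant term.

Finally, fix $\delta\neq0$. Each sum $\sum\chi^a\hat q^b\hat\ell^c$ is, up to a multinomial coefficient, the coefficient of $u^av^b$ in $S_{a+b+c}(P,u\chi+v\hat q+\hat\ell)$. Interpolate in $u$ and $v$. ∎

It therefore suffices to compute $S_m(P,\cdot)$, for each fixed $P$, in size $(mN)^{O(1)}\mathrm{size}(\mathrm{Det})$. In boundary format this follows from Lemma 4:
$$\log\frac{\mathrm{Det}\,A_{f_0+f}}{\mathrm{Det}\,A_{f_0}}=\sum_{m\ge1}\frac{(-1)^{m-1}}mS_m(P,f).$$

In cubic format we obtain the boundary hyperdeterminant through a limit. Since $\mathrm{Det}$ has exponential degree, an arbitrary limit cannot be removed by interpolation. We therefore use a curve of tensors that meets $\Delta$ in only $O(N)$ points.

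### 6.2 Laguerre tensors

Let $k=2N$. For parameters $\alpha,\beta$, define a linear functional on polynomials by
$$L(t^r)=\alpha(\alpha+\beta)\cdots(\alpha+(r-1)\beta).$$
It satisfies the classical Pearson identity of the Laguerre weight,
$$L(tF)=L(\alpha F+\beta tF').\tag{5}$$

**Lemma 6.** Let $A=\mathbb C[\sigma]/(\sigma^v)$ with $v\ge1$, and let $\alpha,\beta\in A$. Let $x,y,z\in A[t]$ have degree at most $k$ and be nonzero modulo $\sigma$. Suppose that
$$L(uyz)=L(xuz)=L(xyu)=0$$
for all $u$ of degree at most $k$. Then $\beta^{3k}L(t^{3k})=0$.

*Proof.* Bars denote reduction modulo $\sigma$. Put $F=xyz$. Dividing successively modulo powers of $\sigma$, we can write, for each $i\ge0$,
$$t^{i+1}x'=Q_xx+u_x,\qquad\deg u_x<\deg\bar x.$$
Then $\deg\bar Q_x\le i$. Do the same for $y$ and $z$.

Apply (5) to $t^iF$. The terms containing $u_x,u_y,u_z$ vanish by hypothesis. We get $L(g_{i+1}F)=0$, where
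$$g_{i+1}=t^{i+1}-(\alpha+i\beta)t^i-\beta(Q_x+Q_y+Q_z).$$
Also $L(g_0F)=0$ for $g_0=1$. Each $\bar g_i$ is monic of degree $i$, and $\sigma$ is nilpotent, so the $g_i$ span $A[t]$ over $A$. Thus $F$ lies in the ideal
$$\mathcal J=\{G:L(gG)=0\text{ for all }g\in A[t]\}.$$

By (5) and the Leibniz rule, $\mathcal J$ is stable under $\vartheta=\beta t\,\frac d{dt}$. Some coefficient $F_r$, with $r\le3k$, is a unit. Applying $\prod_{0\le i\le3k,\ i\ne r}(\vartheta-i\beta)$ to $F$ shows that $\beta^{3k}t^r\in\mathcal J$. Now take $g=t^{3k-r}$. ∎

Let $T_\alpha(x,y,z)=L(xyz)$ on $V_k\times V_k\times V_k$, with $\beta=1$. Put $H(\alpha)=\alpha(\alpha+1)\cdots(\alpha+3k-1)$. Lemma 6 with $A=\mathbb C$ shows that $\mathrm{Det}\,T_\alpha\ne0$ whenever $H(\alpha)\neq0$. Write
$$\frac{\mathrm{Det}(T_\alpha+B)}{\mathrm{Det}\,T_\alpha}=\sum_mR_m(\alpha,B),$$
with $R_m$ homogeneous of degree $m$ in $B$.

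**Lemma 7.** Fix a complex tensor $B$, and let $\lambda$ be a root of $\mathrm{Det}(T_\alpha+\lambda B)$, viewed as an algebraic function of $\alpha$. Then $H/\lambda$ is bounded near every finite $\alpha$ and is $O(\alpha^{6k})$ at infinity. Consequently $H^mR_m$ is a polynomial in $\alpha$ of degree at most $6km$.

*Proof.* Near a finite point, expand $\lambda$ and a singular point of $T_\alpha+\lambda B$ as Puiseux series, all in one field $\mathbb C((\sigma))$. Scale each vector to be integral with nonzero reduction.

If $\mathrm{ord}\,\lambda\le0$, there is nothing to prove. Otherwise, Lemma 6 over $\mathbb C[[\sigma]]/(\lambda)$ shows that $\lambda$ divides $H$.

At infinity put $\beta=1/\alpha$, and multiply the $(i,j,l)$ entry of the tensor by $\beta^{i+j+l}$. This is a change of bases. It turns $T_\alpha$ into the tensor with parameters $(1,\beta)$, and keeps $B$ integral. Now $L(t^{3k})$ is a unit, so the same argument gives $\mathrm{ord}\,\lambda\le\mathrm{ord}\,\beta^{3k}$.

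Finally, $H^mR_m$ is rational in $\alpha$. Up to sign, it is the $m$-th elementary symmetric function of the quantities $H/\lambda$. ∎

### 6.3 The limit

Put $\alpha=1-N+s$ and expand $T_\alpha=T^0+sU^0+O(s^2)$. Let $c=(-1)^{N-1}(N-1)!$. Then
$$L(t^{N-1})=c+O(s),\qquad L(t^r)=c\,(r-N)!\,s+O(s^2)\quad(r\ge N).$$
So $T^0$ depends only on $x,y,z$ modulo $t^N$, and
$$\text{if }x_0\neq0,\text{ then }T^0(x,\cdot,\cdot)\text{ is a perfect pairing on }\mathbb C[t]/(t^N).\tag{6}$$

For a cubic tensor $U$, define a boundary-format tensor on $V_{2N}\times V_N\times V_N$ by
$$U^\flat(x,y,z)=U(x,t^Ny,t^Nz).$$
Then $(U^0)^\flat(x,y,z)=L_*(xyz)$, where $L_*(G)=c\int_0^\infty G(t)\,t^Ne^{-t}\,dt$.

Let $\Lambda$ be the lowest nonzero homogeneous part of $U\mapsto\mathrm{Det}(T^0+U)$, and let $\mu$ be its degree.

**Lemma 8.** We have $\Lambda(U^0)\ne0$. The degree-$m$ part of $B\mapsto\Lambda(U^0+B)/\Lambda(U^0)$ has circuits of size $(mN)^{O(1)}\mathrm{size}(\mathrm{Det})$.

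*Proof.* Choose $B$ with $\Lambda(U^0+B)\ne0$. The polynomial $s^{-\mu}\mathrm{Det}(T_\alpha+s\eta B)$ in $(s,\eta)$ specializes at $s=0$ to $\Lambda(U^0+\eta B)$.

If $\Lambda(U^0)=0$, this polynomial has a root $\eta(s)$ tending to $0$. Since $H$ has a simple zero at $s=0$, the root $\lambda=s\eta(s)$ contradicts Lemma 7.

The required degree-$m$ part is therefore $\lim_{s\to0}s^mR_m$. This is a constant times the value of $H^mR_m$ at $\alpha=1-N$. By Lemma 7, it is a linear combination of the $R_m(\alpha,\cdot)$ for $\alpha=1,\dots,6km+1$. ∎

The second half of the next proof uses a classical fact, whose short argument we include: tangent hyperplanes of a tangent cone are limits of tangent hyperplanes (see [LT]).

**Lemma 9.** We have $\Lambda(U)=\mathrm{Det}(U^\flat)^e\,\Lambda'(U)$, where $e\ge1$ and $\Lambda'$ involves none of the entries $U_{0jl}$ of the $x_0$-slice.

*Proof.* **Step 1: $\mathrm{Det}(U^\flat)$ divides $\Lambda$.** Suppose $U^\flat$ has a singular point with $x_0\neq0$. Write it as $(x,y,z)$, with $y,z\in t^NV_N$.

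The forms $U(x,\cdot,z)$ and $U(x,y,\cdot)$ vanish on $t^NV_N$. By (6) there are $\tilde y,\tilde z$ with
$$T^0(x,\cdot,\tilde z)=-U(x,\cdot,z),\qquad T^0(x,\tilde y,\cdot)=-U(x,y,\cdot).$$
At the point $(x,y+s\tilde y,z+s\tilde z)$, all three partial derivatives of $T^0+sU$ are $O(s^2)$.

Take bases that begin with these three vectors, and delete the entries having at least two zero indices. The result is a degenerate tensor $T^0+sU+O(s^2)$. Hence $\Lambda(U)=0$. Such $U$ are dense in the irreducible hypersurface $\mathrm{Det}(U^\flat)=0$, which proves Step 1.

**Step 2: no other factor involves the $x_0$-slice.** Let $\Phi$ be an irreducible factor of $\Lambda$ that involves some $U_{0jl}$. Consider the hypersurface
$$\mathcal D=\{(s,U):s^{-\mu}\mathrm{Det}(T^0+sU)=0\}.$$
Its part with $s\ne0$ is dense and isomorphic to $\mathbb C^*\times\Delta$. By (G1), the singular point $p$ of $T^0+sU$ defines a rational map from $\mathcal D$ to a projective variety.

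Pass to the normalization of $\mathcal D$, and take a general point of a divisor lying over $\{s=0,\ \Phi=0\}$. There the normalization is smooth and $p$ is regular. We can choose local coordinates $(\sigma,w)$ such that $s$ is a power of $\sigma$ and $w\mapsto U(0,w)$ is a chart of $\{\Phi=0\}$. Represent $p$ by holomorphic vectors $(x,y,z)$.

Differentiate $(T^0+sU)(p)=0$ with respect to $w$. Since $p$ is singular, the terms containing derivatives of $p$ vanish. We obtain $(\partial_wU)(p)=0$. At $\sigma=0$ this says that $d\Phi$ is proportional to $x\otimes y\otimes z$.

The nonzero polynomial $\partial\Phi/\partial U_{0jl}$ does not vanish identically on $\{\Phi=0\}$. So $x_0\ne0$ at our general point.

Now use the equation $T^0(x,\cdot,z)=-sU(x,\cdot,z)$. It shows that $U(x,\cdot,z)$ vanishes on $t^NV_N$. By (6), it also shows that $z$ is $O(s)$ modulo $t^N$. The same holds with $y$ and $z$ interchanged. Hence
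$$sU(\cdot,y,z)=-T^0(\cdot,y,z)=O(s^2).$$
Letting $\sigma\to0$ gives a singular point of $U^\flat$. So $\Phi$ divides the irreducible polynomial $\mathrm{Det}(U^\flat)$. ∎

### 6.4 Conclusion

The weight $t^{N+1}e^{-t}$ is positive, so there is a monic $P_*$ of degree $2N$ with $L_*(t^iP_*)=0$ for $1\le i\le2N$. Moreover $L_*(P_*)\ne0$, since otherwise $L_*(P_*^2)=0$.

For $P$ monic of degree $2N$ and $f$ bilinear, define a cubic tensor $B_{P,f}$ by
$$B_{P,f}^\flat(x,y,z)=x_0\,L_*(P_*)\,f(y,z)-L_*\bigl(x(P-P_*)\bigr)\,y_Nz_N,$$
with all other entries zero. It is linear in $(P-P_*,f)$, and $f$ enters only its $x_0$-slice.

For $1\le i\le2N$, the $i$-th slice of $(U^0+B_{P,f})^\flat$ is $\varphi_i(yz)$, where
$$\varphi_i(F)=L_*\bigl(t^i(F-F_{2N}P)\bigr).$$
These forms vanish at $P$. By positivity of the weight they are independent, already on $V_{2N-1}$. On a factorization $yz=P$, the remaining slice takes the value $L_*(P_*)(1+f(y,z))$.

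Lemmas 4 and 9 now give an identity of power series at $(P,f)=(P_*,0)$:
$$\log\frac{\Lambda(U^0+B_{P,f})}{\Lambda(U^0)}-\log\frac{\Lambda(U^0+B_{P,0})}{\Lambda(U^0)}=e\sum_{m\ge1}\frac{(-1)^{m-1}}m\,S_m(P,f).$$

The sum $S_m(P,f)$ is symmetric in the roots of $P$, with degree at most $m$ in each root. It is therefore a polynomial of degree at most $m$ in the coefficients of $P$. It is also homogeneous of degree $m$ in $f$.

So, up to a nonzero constant, $S_m$ is obtained by truncating the left side at total degree $2m$ and taking the part of degree $m$ in $f$. By Lemma 8 this needs size $(mN)^{O(1)}\mathrm{size}(\mathrm{Det})$. Lemma 5 completes the proof of Theorem C. ∎
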